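\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nn}{\mathbb N}
\newcommand{\rr}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\rT}{\mathrm T}
\newcommand{\rG}{\mathrm G}
\newcommand{\rL}{\mathrm L}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bd}{\mathbf d}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title[Contingency tables with arbitrary margins]{The number of contingency tables\\ with arbitrary margins}
\author{Claude}
\date{Autonomous unpublished manuscript}

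\begin{abstract}
We determine the number of $m\times n$ contingency tables with arbitrary margins up to a factor polynomial in $\min\{m,n\}$. Earlier general bounds leave a gap which is at least exponential in $m+n$. The formula is obtained from Good's \emph{independence heuristic} by replacing each binomial coefficient with a capacity. As an application, we find the order of the error in the original heuristic, up to a logarithmic factor, for all symmetric linear margins.
\end{abstract}

\maketitle

\section{Introduction}

When a good heuristic is disproved, there are two things one can do with it. One can map out the region where it survives, or one can look for a change which makes it true everywhere. For Good's estimate of the number of contingency tables, the first approach has a long history. This paper takes the second.

\smallskip

Let $\ba=(a_1,\ldots,a_m)$ and $\bb=(b_1,\ldots,b_n)$ be vectors of positive integers with the same sum~$N$, where $m,n\ge2$. The \emph{transportation polytope} $\cP=\cP(\ba,\bb)$ consists of the nonnegative real matrices with row sums $\ba$ and column sums $\bb$. Its integer points are the \emph{contingency tables} with \emph{margins} $(\ba,\bb)$, and their number is denoted by $\rT=\rT(\ba,\bb)$. See \cite{DG} for the statistical and combinatorial background. The \emph{independence heuristic} of Good \cite{Good} approximates $\rT$ by
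\begin{equation}\label{eq:Good}
\rG(\ba,\bb)\,:=\,\binom{N+mn-1}{mn-1}^{-1}\,\prod_{i=1}^m\binom{a_i+n-1}{n-1}\,\prod_{j=1}^n\binom{b_j+m-1}{m-1}.
\end{equation}

Asymptotic formulas for $\rT$ are known in three regimes: for sparse margins \cite{BBK,GM}, for uniform margins \cite{CM}, and for \emph{smooth} margins \cite{BH}. Smoothness can be lost abruptly. For $\ba=\bb=(Bn,\ldots,Bn,n,\ldots,n)$ with $n^\delta$ large margins, a macroscopic part of each large row condenses in the corner of the table once $B$ exceeds $1+\sqrt2$, see \cite{B2,DLP,LM}. Lyu and Pak \cite{LP} showed that \eqref{eq:Good} then undercounts by a factor of $\exp\Theta(n^{1+\delta})$.

For arbitrary margins much less is known. Barvinok \cite{B1} determined $\rT$ up to a factor of $N^{O(m+n)}$. Br\"and\'en, Leake and Pak \cite{BLP} improved this factor to $e^{m+n-1}\prod_{i\ge2}(a_i+1)\prod_j(b_j+1)$; see \cite{Sha,LY} for related bounds. All these estimates lose at least a constant factor for each row and each column, and Lyu and Pak saw little hope for a tight estimate in full generality. Very recently, randomized approximation schemes were found \cite{OAI,CL}, but they do not provide a formula.

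\smallskip

We replace each binomial coefficient in \eqref{eq:Good} as follows. For $v\in\rr_+^d$ with integer sum $|v|=a$, let
\[
W(v)\,:=\,\inf_{y\in\rr_{>0}^d}\ \frac{h_a(y_1,\ldots,y_d)}{y_1^{v_1}\cdots y_d^{v_d}}\,,
\]
where $h_a$ is the complete homogeneous symmetric polynomial. Equivalently, $\log W(v)$ is the largest entropy of a random composition of $a$ with mean~$v$. Thus $W(v)\le\binom{a+d-1}{d-1}$, with equality when all coordinates of $v$ agree. Write $M_{i\bullet}$ and $M_{\bullet j}$ for the rows and columns of a matrix~$M$, regard $M$ itself as a vector with $mn$ coordinates, and put
\[
\rG^*(\ba,\bb)\,:=\,\max_{M\in\cP}\ W(M)^{-1}\,\prod_{i=1}^m W(M_{i\bullet})\,\prod_{j=1}^n W(M_{\bullet j}).
\]
Here is the symmetric form of the main theorem.

\begin{corollary}\label{cor:main}
There is an absolute constant $\gamma$ such that, for all margins,
\[
\min\{m,n\}^{-\gamma}\ \le\ \frac{\rT(\ba,\bb)}{\rG^*(\ba,\bb)}\ \le\ \min\{m,n\}^{\gamma}.
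\]
\end{corollary}

There is no assumption on the density, on the shape of the table, or on the ratios of the margins. The error depends neither on $N$ nor on the larger dimension.

The proof has two halves. For the lower bound, we start with independent rows and columns and glue them together one cell at a time. A correlation inequality for integer flows shows that no gluing loses more than the formula predicts. For the upper bound, we release the rows one at a time, from the largest to the smallest. When the $k$-th row is released, the larger rows screen it from the column constraints, and the formula is correct up to a factor $1+O(1/k)$. The product of these factors is polynomial in~$m$.

\section{Main results}

\subsection{Arbitrary margins}
Throughout, $\nn=\{0,1,\ldots\}$, and $c,C$ are positive absolute constants which may change from line to line. For a nonnegative vector or matrix $v$, let
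\[
f(x):=(x+1)\log(x+1)-x\log x,\qquad g(v):=\sum_j f(v_j),\qquad \chi(v):=g(v)-\log W(v).
\]
Since $f(x)$ is the entropy of a geometric variable with mean $x$, the number $\chi(v)\ge0$ is the entropy lost by fixing the sum. A \emph{line} is a row or a column. We write $M_\ell$ for the restriction of $M$ to a line $\ell$, and $\sum'_\ell$ for a sum over all lines except the first row. Define
\[
\log\rL(M)\,:=\,g(M)-{\sum_\ell}'\chi(M_\ell),\qquad \rL(\ba,\bb)\,:=\,\max_{M\in\cP}\rL(M).
\]
The function $W$ is continuous on each simplex, so in all proofs we may assume that $M$ is strictly positive.

\begin{theorem}[Main theorem]\label{thm:main}
For all margins, $\log\rL(M)$ is concave on $\cP$, and $\rL(\ba,\bb)\le\rT(\ba,\bb)$. If $a_1$ is the largest row sum, then
\[
\rL(\ba,\bb)\ \le\ \rT(\ba,\bb)\ \le\ m^{\gamma}\,\rL(\ba,\bb),
\]
where $\gamma$ is an absolute constant.
\end{theorem}

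The polynomial factor cannot be removed, see \S\ref{ss:sharp}. Concavity has the following consequence.

\begin{corollary}\label{cor:alg}
A deterministic algorithm approximates $\rT(\ba,\bb)$ within a factor of $\min\{m,n\}^{O(1)}$, in time polynomial in $m+n+\log N$.
\end{corollary}

\subsection{The typical table}
Barvinok's \emph{typical table} $Z$ is the maximizer of $g$ on $\cP$; its entries are positive \cite{B2}. Put
\[
\sigma^2(x):=x(1+x),\qquad V(v):=\sum_j\sigma^2(v_j),\qquad \kappa(v):=\frac1{V(v)}+\frac1{V(v)^2}\sum_j\sigma^4(v_j).
\]
The number $\kappa(v)\le2$ is small when the variance $V(v)$ is large and is spread over many coordinates.

\begin{theorem}\label{thm:typical}
For all margins such that $a_1$ is the largest row sum,
\[
\log\rT(\ba,\bb)\,=\,g(Z)-\frac12\,{\sum_\ell}'\log\bigl(2\pi V(Z_\ell)\bigr)+O\Bigl(\log m+{\sum_\ell}'\kappa(Z_\ell)\Bigr).
\]
\end{theorem}

\begin{corollary}\label{cor:sym}
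Fix $\varepsilon>0$. If $\ba=\bb$ and $a_i\ge\varepsilon n$ for all $i$, then
\[
\rT(\ba,\ba)\,=\,n^{O_\varepsilon(1)}\cdot N\,e^{g(Z)}\,\prod_{i=1}^n\frac1{2\pi V(Z_{i\bullet})}\,.
\]
\end{corollary}

No smoothness is required here, so the same formula holds below, at and above the condensation threshold.

\subsection{The error in the independence heuristic}
We return to \eqref{eq:Good}. Let $\ba=\bb$, let $x_i=a_i/n$, and let $\lambda=N/n^2$ be the average entry. Define
\[
x_c:=\lambda+\sqrt{\lambda(1+\lambda)},\qquad R:=\sum_i(x_i-\lambda)^2,\qquad Q:=\sum_i(x_i-x_c)_+^2.
\]

\begin{theorem}\label{thm:ratio}
Fix $K>1$, and suppose that $1/K\le x_i\le K$ for all $i$. Then, with constants depending only on $K$,
\[
c\,\bigl(R^2+nQ\bigr)-C\log n\ \le\ \log\frac{\rT(\ba,\ba)}{\rG(\ba,\ba)}\ \le\ C\bigl(R^2\log n+nQ+\log n\bigr).
\]
\end{theorem}

Thus the heuristic undercounts for two separate reasons. The term $R^2$ measures the spread of the margins, and the term $nQ$ measures condensation. In the example from the introduction, with $0<\delta<1$ and $B>1$, the first term has order $n^{2\delta}$. The second vanishes for $B\le1+\sqrt2$, and has the order $n^{1+\delta}$ found in \cite{LP} for $B>1+\sqrt2$.

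\section{Proof of Theorem~\ref{thm:main}: concavity and the lower bound}

\subsection{Preliminaries}
The \emph{capacity} of a function $F:\nn^d\to\rr_+$ at $v$ is
\[
\Cp_v(F):=\inf_{w>0}\ w^{-v}\sum_xF(x)\,w^x.
\]
Thus $\Cp_v(1)=e^{g(v)}$, and $W(v)$ is the capacity of the indicator of $\{|x|=|v|\}$.

A random variable $X\in\nn$ is \emph{subgeometric} if $l\mapsto\Pb(X\ge l)$ is log-concave. Its tail then crosses the tail of the geometric variable $Y$ with the same mean at most once, and so
\begin{equation}\label{eq:cx}
\E\varphi(X)\le\E\varphi(Y)\qquad\text{for all convex }\varphi.
\end{equation}
Random variables $S_1,\ldots,S_k$ are \emph{negatively orthant dependent} (NOD) if
\begin{gather*}
\Pb(S_i\ge t_i\ \forall i)\le\prod_i\Pb(S_i\ge t_i),\\
\Pb(S_i\le t_i\ \forall i)\le\prod_i\Pb(S_i\le t_i)
\end{gather*}
for all $t$. It follows that $\E\prod\varphi_i(S_i)\le\prod\E\varphi_i(S_i)$ whenever the $\varphi_i\ge0$ are all nondecreasing or all nonincreasing.

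\subsection{Networks}
A \emph{network} is a finite directed graph in which each edge $e$ has a weight $w_e>0$ and an interval $I_e\subseteq\mathbb Z$. A \emph{flow} is a vector $x\in\prod I_e$. It has weight $w^x$, and $\partial x$ denotes its vector of net inflows at the vertices. Let $F(\bd)$ be the total weight of the flows with $\partial x=\bd$. In all our networks there are finitely many such flows.

\begin{lemma}\label{lem:ray}
For all vertices $r,s,t$, not necessarily distinct,
\[
F(\bd)\,F(\bd+\mathbf e_s+\mathbf e_t-2\mathbf e_r)\ \le\ F(\bd+\mathbf e_s-\mathbf e_r)\,F(\bd+\mathbf e_t-\mathbf e_r).
\]
\end{lemma}

The case $s=t$ is contained in \cite{LY}. We use the same pair decomposition, which goes back to \cite{CI}.

\begin{proof}
We may assume that the intervals are finite. Each side is a sum over pairs of flows $(x,x')$; we compare the terms with a given value of $x+x'$. They have equal weights. The difference $y=x-x'$ is constrained by $|y_e|\le B_e$ and $y_e\equiv B_e\pmod2$, for some $B_e\ge0$. Let $\#_B(\bd')$ be the number of such $y$ with $\partial y=\bd'$. It suffices to prove
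\[
\#_B(\bd')\le\#_B(\mathbf e_s-\mathbf e_t)\qquad\text{for all }\ \bd'\equiv\mathbf e_s-\mathbf e_t\pmod 2.
\]
Encode two distinct vectors $y,y'$ counted by $\#_B(\bd')$ by $\frac12(y+y')$ and the integer circulation $\eta=\frac12(y-y')$. This gives
\[
\#_B(\bd')\bigl(\#_B(\bd')-1\bigr)\,=\sum_{\eta\ne0,\ \partial\eta=0}\#_{B-(|\eta_e|)_e}(\bd').
\]
By induction on $\sum B_e$, the right side does not decrease when $\bd'$ is replaced with $\mathbf e_s-\mathbf e_t$. It remains to note that $\#_B(\bd')\ge1$ implies $\#_B(\mathbf e_s-\mathbf e_t)\ge1$. Indeed, in that case the edges with odd $B_e$ split into cycles and, if $s\ne t$, one trail from $t$ to $s$. Send one unit along each of them.
\end{proof}

\begin{lemma}\label{lem:nod}
Choose a flow with given net inflows, with probability proportional to its weight. Let $S_1,\ldots,S_k$ be its totals over disjoint sets of edges, where all these edges leave the same vertex $r$ and have interval $\nn$. Then the $S_i$ are subgeometric and NOD.
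\end{lemma}

\begin{proof}
Let the edges of the $i$-th set leave a new vertex $r_i$ instead, and add an edge $r\to r_i$ with weight $1$ and interval $\nn$. For $t\in\nn^k$, the event $\{S_i\ge t_i\ \forall i\}$ has weight $\Phi(t)=F\bigl(\bd+\sum t_i(\mathbf e_r-\mathbf e_{r_i})\bigr)$. By Lemma~\ref{lem:ray}, the ratio $\Phi(t+\mathbf e_i)/\Phi(t)$ is nonincreasing in every coordinate of $t$, wherever it is defined. This gives log-concavity of the tails and, by telescoping, the first orthant inequality. For the second, give the new edges the interval $-\nn$ and telescope downwards from a large~$t$.
\end{proof}

\subsection{Concavity}
On vectors with zero sum, the Hessian of $\log W$ at $v$ is $-\Sigma^{-1}$, where $\Sigma$ is the covariance matrix of the maximum entropy composition with mean~$v$. This composition is a random flow through $d$ parallel edges. By Lemma~\ref{lem:nod} and \eqref{eq:cx}, we have $\Sigma_{ij}\le0$ for $i\ne j$, and $\Sigma_{jj}\le\sigma^2(v_j)$. Since $\Sigma$ has zero row sums, $\Sigma\preceq2\operatorname{diag}\sigma^2(v_j)$. As $f''=-1/\sigma^2$, the function $\log W-\frac12g$ is concave on the simplex. Therefore so is
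\[
\log\rL(M)\,=\,\tfrac12\,g(M_{1\bullet})+{\sum_\ell}'\bigl(\log W(M_\ell)-\tfrac12\,g(M_\ell)\bigr).
\]

\subsection{The lower bound}
\begin{lemma}\label{lem:prod}
Let $k_1,k_2$ be concave functions on $\{0,\ldots,N+1\}$, and let $0<v<N+1$. Then
\[
\Cp_v(e^{k_1})\,\Cp_v(e^{k_2})\le e^{f(v)}\Cp_v(e^{k_1+k_2}).
\]
\end{lemma}

\begin{proof}
Let $\Phi(s,t)=\log\Cp_v(e^{sk_1+tk_2})$, and let $X$ have law proportional to $e^{sk_1(x)+tk_2(x)}w^x$ for the optimal $w$. Then
\[
\partial_s\partial_t\Phi=\Cov(k_1,k_2)-\frac{\Cov(k_1,X)\Cov(k_2,X)}{\Var X}=\E\bigl[\tilde k_1(X)\,k_2(X)\bigr],
\]
where $\tilde k_1$ is $k_1$ minus its projection onto the affine functions. Since $\tilde k_1$ is concave, $\{\tilde k_1\ge0\}$ is an interval. Subtract from $k_2$ its chord over this interval, or a supporting line if the interval is a point. The expectation is unchanged, and the product becomes nonnegative. Hence $\Phi(1,0)+\Phi(0,1)\le\Phi(1,1)+\Phi(0,0)$. Finally, $\Phi(0,0)\le f(v)$.
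\end{proof}

Fix $M\in\cP$. To \emph{cut} a cell $(i,j)$ with $i\ge2$ means to give it two entries, one counted only in row $i$ and the other only in column $j$. For a set $A$ of cut cells, consider the arrays in which all lines except the first row have the prescribed sums. Let $\mathcal C_A$ be the capacity of their indicator, at the point which assigns $M_{ij}$ to every entry of the cell $(i,j)$. Then $\mathcal C_\varnothing\le\rT$. If all cells in rows $2,\ldots,m$ are cut, then $\mathcal C_A=\prod'_\ell W(M_\ell)$. So the inequality $\rL(M)\le\rT$ follows from
\begin{equation}\label{eq:glue}
\mathcal C_{A\cup\{(i,j)\}}\ \le\ e^{f(M_{ij})}\,\mathcal C_A .
\end{equation}

To prove \eqref{eq:glue}, fix the weights of the entries in all other cells. Let $K(x,y)$ be the total weight of the arrays in which the two entries of $(i,j)$ are $x$ and $y$, and put $v=M_{ij}$. It suffices to show that
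\begin{equation}\label{eq:glue2}
\Cp_{(v,v)}(K)\le e^{f(v)}\,\Cp_v\bigl(x\mapsto K(x,x)\bigr),
\end{equation}
since we can then take the infimum over the other weights.

Form a network whose vertices are the lines, and denote the first row by $o$. An uncut cell is an edge from its row to its column. A cut cell is a pair of edges, from its row to $o$ and from $o$ to its column. Omit the cell $(i,j)$. Then, for a suitable $\bd$,
\[
K(x,y)=F\bigl(\bd+x(\mathbf e_i-\mathbf e_o)+y(\mathbf e_o-\mathbf e_j)\bigr).
\]
Now join $o$ with $i$ and with $j$, in both directions, by edges of weight $\varepsilon$ and interval $\{0,\ldots,N+1\}$. The resulting function is positive on $\{0,\ldots,N+1\}^2$, and decreases to $K$ as $\varepsilon\downarrow0$. Let $k$ be its logarithm. Lemma~\ref{lem:ray} with $r=o,i,j$ gives, respectively,
\begin{align*}
k(x,y+1)+k(x+1,y)&\le k(x,y)+k(x+1,y+1),\\
k(x,y)+k(x+2,y+1)&\le k(x+1,y)+k(x+1,y+1),\\
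k(x,y)+k(x+1,y+2)&\le k(x,y+1)+k(x+1,y+1).
\end{align*}
Define $k_1$ and $k_2$ by $k_1(0)=0$,
\[
k_1(x+1)-k_1(x)=k(x+1,x)-k(x,x),\qquad k_2(x)=k(x,x)-k_1(x).
\]
By the second and third inequalities, $k_1$ and $k_2$ are concave. By the first, $k(x,y)\le k_1(x)+k_2(y)$ for all $x,y$. Apply Lemma~\ref{lem:prod} and let $\varepsilon\downarrow0$. This proves \eqref{eq:glue2}, and with it the lower bound. \qed

\section{Proof of Theorem~\ref{thm:main}: the upper bound}

For a positive vector $v$ with integer sum $a$, let $Y^v$ have independent geometric coordinates with means $v_j$, and let $P(v):=\Pb(|Y^v|=a)$. The substitution $y_j=e^{\theta_j}v_j/(1+v_j)$ in the definition of $W$ gives
\begin{equation}\label{eq:chi}
e^{-\chi(v)}\,=\,\inf_{\theta\in\rr^d}\ \E\bigl[e^{\theta\cdot(Y^v-v)};\,|Y^v|=a\bigr]\ \le\ P(v).
\end{equation}
Let $D(v\|z):=g(z)+\nabla g(z)\cdot(v-z)-g(v)\ge0$. The next lemma is proved in Section~\ref{sec:line}.

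\begin{lemma}\label{lem:line}
Let $v$ be a positive vector with integer sum, and let $V=V(v)$. Then:
\begin{enumerate}
\item[(i)] both $P(v)$ and $e^{-\chi(v)}$ lie between $c/\sqrt V$ and $C/\sqrt V$;
\item[(ii)] the infimum in \eqref{eq:chi} is attained at some $\theta$ with $-C/\sqrt V\le\theta_j\le0$ for all $j$;
\item[(iii)] $\chi(v)=-\log P(z)-D(v\|z)$ for some $z$ with $|z|=|v|$ and $c\,v_j\le z_j\le Cv_j$.
\end{enumerate}
\end{lemma}

We also use the following simple case of Efron's theorem \cite{Efr}: if two independent random variables have log-concave laws on $\nn$, then each of them, conditioned on their sum, is stochastically nondecreasing in that sum. Recall that convolution preserves log-concavity.

\subsection{Releasing the lines}
Order both margins decreasingly, and let $M$ be the mean of the uniformly random table. Its entries are positive, and they are nonincreasing along rows and columns. Indeed, condition on all rows except rows $i$ and~$k$. These two rows are then distributed as one and the same vector of independent uniform variables, conditioned to have sum $a_i$ or $a_k$ respectively, and Efron's theorem applies. The argument for columns is the same.

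For a set $\cS$ of lines, let $\mathcal C(\cS)$ be the capacity at $M$ of the indicator of those matrices in $\nn^{m\times n}$ whose lines in $\cS$ have the prescribed sums. Then $\mathcal C(\varnothing)=e^{g(M)}$. If $\cS$ contains all lines except possibly the first row, then $\mathcal C(\cS)=\rT$, because the weights $w=1$ are optimal by the choice of~$M$.

In general, $M$ lies in the relative interior of the convex hull of these matrices, so the infimum is attained at some weights $w$. The probability measure $\nu_\cS(X)\propto w^X$ on these matrices has mean~$M$. Under $\nu_\cS$, each entry which lies on no line of $\cS$ is geometric and independent of all other entries. Changing the weights only on a line $\ell\notin\cS$, we get
\begin{equation}\label{eq:step}
\frac{\mathcal C(\cS\cup\{\ell\})}{\mathcal C(\cS)}\ \le\ \inf_\theta\ \E_{\nu_\cS}\bigl[e^{\theta\cdot(X_\ell-M_\ell)};\,|X_\ell|=|M_\ell|\bigr].
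\end{equation}

\begin{prop}\label{prop:key}
Let $2\le k\le m$. Let $\ell$ be the $k$-th row, and let $\cS$ consist of the rows $i>k$ and the columns $j>7$. Then the right side of \eqref{eq:step} is at most $(1+C/k)\,e^{-\chi(M_\ell)}$.
\end{prop}

\begin{proof}[\textbf{Proof of the upper bound}]
Start with all lines except the first row, and remove them in three stages.

First remove the columns $j\le7$. When column $j$ is removed, $X_{1j}$ is an independent geometric variable, so \eqref{eq:step} with $\theta=0$ is at most $1/(1+M_{1j})$. Since $V(M_{\bullet j})\le m(1+M_{1j})^2$, this is at most $C\sqrt m\,e^{-\chi(M_{\bullet j})}$ by Lemma~\ref{lem:line}(i).

Next remove the rows $2,\ldots,m$ in this order, using Proposition~\ref{prop:key}. Finally remove the remaining columns. For each of these, the right side of \eqref{eq:step} equals $e^{-\chi(M_{\bullet j})}$ by \eqref{eq:chi}. Multiplying, we obtain
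\[
\rT\ \le\ (C\sqrt m)^7\,\prod_{k=2}^m\Bigl(1+\frac Ck\Bigr)\,\rL(M)\ \le\ m^\gamma\,\rL(\ba,\bb).\qedhere
\]
\end{proof}

The rest of this section proves Proposition~\ref{prop:key}. For $n\le7$ it is immediate from \eqref{eq:chi}, so let $n>7$. All expectations are now taken under $\nu_\cS$.

\subsection{Screening}
Write $X_j=X_{kj}$, $v_j=M_{kj}$ and $\sigma_j^2=\sigma^2(v_j)$, so that $\sigma_1\ge\sigma_2\ge\cdots$. For $j>7$, put $S_j=X_{1j}+\cdots+X_{kj}$. Given all $S_j$, the vectors $(X_{1j},\ldots,X_{kj})$, $j>7$, are independent compositions of the $S_j$, with probabilities proportional to $\prod_iw_{ij}^{x_i}$. Let $u_j(s)$ be the mean of the last part in such a composition of $s\in\nn$. Set
\[
u_j:=u_j(S_j)=\E[X_j\mid S_j],\qquad \Delta_j:=u_j-v_j .
\]
Merge the rows $i\le k$ and the columns $j\le7$ into a single vertex, and discard the loops. Then $\nu_\cS$ is a random flow, and the cells with $i\le k$, $j>7$ are edges leaving this vertex. By Lemma~\ref{lem:nod}, the variables $S_j$ are NOD, each pair $(X_j,S_j-X_j)$ is NOD, and each $X_j$ is subgeometric.

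\begin{lemma}\label{lem:screen}
Fix $j>7$ and drop it from the notation. Then:
\begin{enumerate}
\item[(i)] $0\le u(s+1)-u(s)\le1/k$ for all $s$;
\item[(ii)] given $S$, the law of $X$ is log-concave and nonincreasing, and $u^2-\E\bigl[\binom X2\mid S\bigr]\le\sigma^2(u)/k$;
\item[(iii)] $\E\Delta^2\le2\sigma^2/k$ \ and \ $\E\Delta^8\le C\sigma^2(1+\sigma^2)^3/k^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $i<k$ and $w_{ij}/w_{kj}=e^{2\beta}$. Given $X_{ij}+X_{kj}=l$, the mean of $X_{ij}-X_{kj}$ is $(l+1)\coth\bigl((l+1)\beta\bigr)-\coth\beta$, or $0$ if $\beta=0$. For $l\ge1$ this has the sign of $\beta$, so $M_{ij}\ge M_{kj}$ forces $\beta\ge0$. The expression is then nondecreasing in~$l$. By Efron's theorem, both $X_{kj}$ and $X_{ij}+X_{kj}$ are stochastically nondecreasing in~$s$. Hence, when $s$ increases by one, the mean of each of the $k$ parts increases by at least $u(s+1)-u(s)\ge0$. These increments add up to~$1$.

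(ii) Given $S=s$, the probability of $X=x$ is proportional to $w_{kj}^x\,h_{s-x}(w_{1j},\ldots,w_{k-1,j})$. This is log-concave, and it is nonincreasing because $h_{r+1}\ge w_{1j}h_r\ge w_{kj}h_r$. Given also $X\ge l$, the variable $X-l$ has mean $u(s-l)$. So, conditionally on $S=s$,
\[
\E\binom X2=\sum_{l\ge1}\Pb(X\ge l)\,u(s-l)\ \ge\ u^2-\frac1k\,\E\binom{X+1}2\ \ge\ u^2-\frac{\sigma^2(u)}k,
\]
by (i) and \eqref{eq:cx}.

(iii) By (ii), $\Var(X\mid S)\ge(1-2/k)\,\sigma^2(u)$. Since $\E\sigma^2(u)=\sigma^2+\E\Delta^2$, we get
\[
\sigma^2\ge\Var X\ge(1-2/k)(\sigma^2+\E\Delta^2)+\E\Delta^2,
\]
that is, $\E\Delta^2\le\sigma^2/(k-1)$.

Next, \eqref{eq:cx} gives $\E X^8\le C\sigma^2(1+\sigma^2)^3$. By Jensen's inequality, this settles the second bound for bounded~$k$. For large $k$, let $\varphi(s)=(u(s)-v)^7$. This function is nondecreasing, so $\E[(X-v)\varphi(S-X)]\le0$ by negative dependence. Using (i), we get
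\begin{align*}
\E\Delta^8=\E\bigl[(X-v)\varphi(S)\bigr]&\le\E\bigl[X\bigl(\varphi(S)-\varphi(S-X)\bigr)\bigr]\le\frac7k\,\E\bigl[X^2(|\Delta|+X/k)^6\bigr]\\
&\le\frac Ck\,\E\bigl[(\sigma^2+|\Delta|+\Delta^2)\,\Delta^6\bigr]+\frac C{k^7}\,\E X^8,
\end{align*}
where we used $\E[X^2\mid S]\le2\sigma^2(u)$. By Young's inequality,
\[
\frac Ck\bigl(\sigma^2\Delta^4+|\Delta|^5\bigr)\le\frac14\Delta^6+C'\,\frac{(1+\sigma^2)^3}{k^3}.
\]
Multiply by $\Delta^2$ and substitute. For large $k$ the terms with $\E\Delta^8$ are absorbed by the left side, and the bound on $\E\Delta^2$ finishes the proof.
\end{proof}

Put $U:=1+\sum_{j>7}\sigma_j^2$, and write $\|\cdot\|_p$ for the $L^p$ norm. Rosenthal's inequality holds for centered NOD variables \cite{AFB}: $\E(\sum\eta_j)^8\le C\bigl(\sum\E\eta_j^8+(\sum\E\eta_j^2)^4\bigr)$. It applies to $\eta_j=c_j\Delta_j$ when $c_j\ge0$. Splitting arbitrary complex coefficients into four parts, we obtain
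\begin{equation}\label{eq:ros}
\Bigl\|\sum_{j>7}c_j\Delta_j\Bigr\|_8\le C\max_j|c_j|\,\sqrt{U/k},\qquad\quad \Bigl\|\sum_{j>7}\Delta_j^2\Bigr\|_4\le CU/k.
\end{equation}
The second bound follows from the first by taking random signs for the $c_j$.

\subsection{A monotone majorant}
Let $\psi_u(\zeta):=1/(1+u-u\zeta)$ be the generating function of the geometric law with mean~$u$.

\begin{lemma}\label{lem:maj}
For every $C_0$ there is $c_0\in(0,\frac14]$ with the following property. Let $X\in\nn$ have a log-concave nonincreasing law with mean $u$. If $-C_0\le\theta\le0$ and $|t|\le\pi$, then
\[
\bigl|\E e^{(\theta+it)X}\bigr|\ \le\ H(u):=\tfrac12\bigl(1+\psi_u(e^\theta)^2\bigr)-c_0\min\{1,\sigma^2(u)\,t^2\}.
\]
The function $H$ is nonincreasing, takes values in $[\frac14,1]$, and satisfies
\begin{equation}\label{eq:H2}
H(u)^2\le1+2\theta u+5\theta^2\sigma^2(u)-\tfrac12c_0\min\{1,\sigma^2(u)\,t^2\}.
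\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:cx}, $\E e^{\theta X}\le\psi_u(e^\theta)\le\frac12(1+\psi_u(e^\theta)^2)$. If $\psi_u(e^\theta)\le\frac14$ or $u=0$, the bound is clear. Otherwise $|\theta|u\le C$, and we put $l=\lceil u/2\rceil$.

We claim that $\Pb(X=l)\ge cu/(1+u)^2$. For $u\le\frac14$ we have $\Pb(X=1)\ge\E X-\E X(X-1)\ge u-2u^2$. For $u>\frac14$ we have $\E X^2\le6u^2$, so $\E[X;\,u/2\le X\le24u]\ge u/4$, and the claim follows by monotonicity.

Therefore the law of $X$ dominates $cu/(1+u)$ times the law of a uniform variable $J\in\{0,\ldots,l\}$. With $J'$ an independent copy of $J$, and since $|\theta|l\le C$,
\[
\bigl(\E e^{\theta J}\bigr)^2-\bigl|\E e^{(\theta+it)J}\bigr|^2=\E\bigl[e^{\theta(J+J')}\bigl(1-\cos t(J-J')\bigr)\bigr]\ge c\min\{1,l^2t^2\}.
\]
Hence
\[
\E e^{\theta X}-\bigl|\E e^{(\theta+it)X}\bigr|\ \ge\ \frac{c\,u}{1+u}\min\{1,l^2t^2\}\ \ge\ c_0\min\{1,\sigma^2(u)t^2\}.
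\]
For \eqref{eq:H2}, use $H^2\le\frac12(1+\psi_u(e^\theta)^4)-\frac12c_0\min\{1,\sigma^2(u)t^2\}$ and $(1+x)^{-4}\le1-4x+10x^2$, with $x=u(1-e^\theta)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}
Let $V=V(v)$, so that $1\le U\le2V$, and take $\theta$ from Lemma~\ref{lem:line}(ii). For $|t|\le\pi$, put
\[
\zeta_j=e^{\theta_j+it},\qquad \omega_j=\zeta_j-1,\qquad \tau=t^2+1/V,\qquad \psi_j=\psi_{v_j}(\zeta_j).
\]
Then $|\zeta_j|\le1$ and $|\omega_j|^2\le C\tau$. For $j>7$ and $0\le\xi\le1$, put
\[
\delta_j=\E\bigl[\zeta_j^{X_j}\mid S_j\bigr]-\psi_j,\qquad \phi_j=\psi_j+\xi\delta_j,\qquad \Pi(\xi)=\prod_{j>7}\phi_j .
\]
By Fourier inversion and \eqref{eq:chi},
\begin{equation}\label{eq:four}
\E\bigl[e^{\theta\cdot(X_\ell-v)};\,|X_\ell|=a_k\bigr]-e^{-\chi(v)}=\frac{e^{-\theta\cdot v}}{2\pi}\int_{-\pi}^{\pi}e^{-ia_kt}\prod_{j\le7}\psi_j\cdot\bigl(\E\Pi(1)-\Pi(0)\bigr)\,dt .
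\end{equation}
By Lemma~\ref{lem:line}(i), it suffices to bound this by $C/(k\sqrt V)$. In Steps 1--3, all sums and products run over $j>7$.

\smallskip\noindent
\emph{Step 1: the size of the product.} Let $H_j$ be the majorant of Lemma~\ref{lem:maj} for $\theta_j$. Then $|\phi_j|\le\bar H_j:=(1-\xi)H_j(v_j)+\xi H_j(u_j)$. This is a nonincreasing function of $S_j$, and it is at least~$\frac14$.

The variable $s=\sigma^2(u_j)$ satisfies $\sigma_j^2\le\E s\le2\sigma_j^2$ and $\E s^2\le\E\sigma^4(X_j)\le C(\sigma_j^2+\sigma_j^4)$. So, by Cauchy--Schwarz,
\[
\E\min\{1,st^2\}\ \ge\ \E\frac{st^2}{1+st^2}\ \ge\ \frac{t^2(\E s)^2}{\E s+t^2\,\E s^2}\ \ge\ \frac{c\,\sigma_j^2t^2}{1+\sigma_j^2t^2}\,.
\]
Now combine \eqref{eq:H2}, the NOD property of the $S_j$, and the bound $\sum\theta_j^2\sigma_j^2\le C$. For all $\xi$ we get
\begin{equation}\label{eq:E}
\Bigl\|\prod\bar H_j\Bigr\|_2\le C\mathcal E,\qquad\text{where}\quad \mathcal E:=\exp\Bigl(\sum\theta_jv_j-c\sum\frac{\sigma_j^2t^2}{1+\sigma_j^2t^2}\Bigr).
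\end{equation}

\noindent
\emph{Step 2: one factor.} We have $\zeta^x=1+x\omega+\omega^2\sum_{l\ge1}\zeta^{l-1}(x-l)_+$ and $\sum_{l\ge1}(x-l)_+=\binom x2$. Thus \eqref{eq:cx} and Lemma~\ref{lem:screen}(ii) give
\[
\bigl|\E[\zeta_j^{X_j}\mid S_j]-\psi_{u_j}(\zeta_j)\bigr|\le|\omega_j|^2\,\sigma^2(u_j)/k .
\]
Moreover,
\[
\psi_{u_j}(\zeta_j)-\psi_j=\Delta_j\omega_j\,\psi_j\,\psi_{u_j}(\zeta_j)=\Delta_j\omega_j\psi_j^2+\Delta_j^2\omega_j^2\,\psi_j^2\,\psi_{u_j}(\zeta_j).
\]
Since $\E\Delta_j=0$, the second form yields $|\E\delta_j|\le C\tau\sigma_j^2/k$. Both $\phi_j$ and $\psi_j\psi_{u_j}(\zeta_j)$ differ from $1$ by at most $(u_j+v_j)|\omega_j|$. So the first form yields
\[
\delta_j=\Delta_j\omega_j\phi_j+r_j,\qquad\text{where}\quad |r_j|\le C\tau\bigl(\sigma^2(u_j)/k+v_j|\Delta_j|+\Delta_j^2\bigr).
\]
We have $\sigma^2(u_j)=\sigma_j^2+(1+2v_j)\Delta_j+\Delta_j^2$ and $\sum v_j|\Delta_j|\le(U\sum\Delta_j^2)^{1/2}$. Hence \eqref{eq:ros} gives $\|\sum|r_j|\|_4\le C\tau U/\sqrt k$.

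\smallskip\noindent
\emph{Step 3: Taylor expansion.} By Step 2 and \eqref{eq:E} with $\xi=0$, we have $|\E\Pi'(0)|\le C\mathcal E\tau U/k$. Next, substitute $\delta_j=\Delta_j\omega_j\phi_j+r_j$ into $\Pi''=\sum_{j\ne l}\delta_j\delta_l\prod_{p\ne j,l}\phi_p$. Since $\bar H_j\ge\frac14$, omitted factors cost only a constant, and we obtain
\[
|\Pi''(\xi)|\le C\prod\bar H_j\cdot\Bigl(\Bigl|\sum\Delta_j\omega_j\Bigr|^2+\sum|\Delta_j\omega_j|^2+\Bigl(\sum|r_j|\Bigr)^2\Bigr).
\]
By Cauchy--Schwarz, \eqref{eq:ros} and \eqref{eq:E}, we get $\E|\Pi''(\xi)|\le C\mathcal E(\tau U+\tau^2U^2)/k$. As $\tau U\le2+Ut^2$, it follows that
\begin{equation}\label{eq:diff}
|\E\Pi(1)-\Pi(0)|\ \le\ \frac Ck\,\mathcal E\,\tau U\,(1+Ut^2).
\end{equation}

\noindent
\emph{Step 4: integration.} For $j\le7$ we have $e^{-\theta_jv_j}|\psi_j|\le C(1+\sigma_j^2t^2)^{-1/2}$. Put $A=1+\sigma_7^2t^2$. As the $\sigma_j$ are nonincreasing,
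\[
\mathcal E\,e^{-\sum_{j>7}\theta_jv_j}\le e^{-c(U-1)t^2/A}\le C\bigl(1+(U-1)t^2/A\bigr)^{-7/2}.
\]
For $j\le7$ we also have $(1+\sigma_j^2t^2)\bigl(1+(U-1)t^2/A\bigr)\ge1+(\sigma_j^2+U-1)t^2$. This is at least $c(1+Ut^2)$ because $|t|\le\pi$, and for $j=1$ it is at least $1+Vt^2/7$. Therefore
\[
e^{-\theta\cdot v}\,\mathcal E\prod_{j\le7}|\psi_j|\ \le\ C\,(1+Vt^2)^{-1/2}(1+Ut^2)^{-3}.
\]
By \eqref{eq:diff}, and since $\tau=(1+Vt^2)/V$, the right side of \eqref{eq:four} is at most
\[
\frac{CU}{kV}\int_\rr\frac{\sqrt{1+Vt^2}}{(1+Ut^2)^2}\,dt\ \le\ \frac{CU}{kV}\Bigl(\frac1{\sqrt U}+\frac{\sqrt V}U\Bigr)\ \le\ \frac C{k\sqrt V}\,.
\]
This completes the proofs of Proposition~\ref{prop:key} and Theorem~\ref{thm:main}. \qed

\section{Proofs of Theorem~\ref{thm:typical} and the corollaries}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:main}}]
By symmetry, assume $m\le n$. Let $\rL_i(M)$ be defined like $\rL(M)$, with row $i$ in place of the first row. The function maximized in the definition of $\rG^*$ equals $\rL_i(M)\,e^{\chi(M)-\chi(M_{i\bullet})}$, for every~$i$. By Lemma~\ref{lem:line}(i), the last factor has order $\bigl(V(M)/V(M_{i\bullet})\bigr)^{1/2}$. This is at least $1$ for all $i$, and at most $\sqrt m$ for some $i$. Theorem~\ref{thm:main} now gives $c\,m^{-\gamma}\,\rT\le\rG^*\le C\sqrt m\,\rT$. Since $m\ge2$, the constants can be absorbed into the exponent.
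\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:alg}}]
The number $h_a(y)$ is the sum of the first row of the $a$-th power of the matrix $(y_j\mathbf 1_{j\ge i})_{ij}$. Repeated squaring in floating point arithmetic involves no cancellation, and gives $\log h_a(y)$ to any required accuracy in polynomial time. By Lemma~\ref{lem:line}(ii), computing $\chi(v)$ amounts to minimizing a convex function over a cube of bounded side, after the zero coordinates of $v$ are deleted. The ellipsoid method \cite[\S4.3]{GLS} does this in polynomial time. We can therefore evaluate the concave function $\log\rL(M)$, and a second application of the ellipsoid method maximizes it over $\cP$ with additive error~$1$. Now apply Theorem~\ref{thm:main}, transposing first if $m>n$.
\end{proof}

Let $\Lambda(v):=\frac12\log(2\pi V(v))$. The following lemma is also proved in Section~\ref{sec:line}.

\begin{lemma}\label{lem:gauss}
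For positive vectors $v,z$ with the same integer sum,
\[
\chi(z)\le\Lambda(z)+C\kappa(z)\qquad\text{and}\qquad \chi(v)\ge\Lambda(z)-\tfrac12D(v\|z)-C\kappa(z).
\]
\end{lemma}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:typical}}]
By Theorem~\ref{thm:main}, it suffices to estimate $\log\rL(\ba,\bb)$. For the lower bound, take $M=Z$ and use the first inequality of Lemma~\ref{lem:gauss}. For the upper bound, note that $g(M)=g(Z)-D(M\|Z)$ on $\cP$, by the optimality of~$Z$. Each cell lies on two lines, so $\sum'_\ell\frac12D(M_\ell\|Z_\ell)\le D(M\|Z)$. It remains to apply the second inequality to each line.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:sym}}]
Order the margins decreasingly. The matrix $Z$ is symmetric, so the Lagrange conditions give $z_{ij}=1/(e^{\alpha_i+\alpha_j}-1)$ with $0<\alpha_1\le\cdots\le\alpha_n$. From $\varepsilon n\le a_i\le n/(e^{\alpha_i}-1)$ we see that $\alpha_i=O_\varepsilon(1)$. Thus $\sigma^2(z_{ij})$ has order $(\alpha_i+\alpha_j)^{-2}$. In row $i$, each of the first $i$ variances is therefore comparable with the largest one, and $\kappa(Z_{i\bullet})=O_\varepsilon(1/i)$. Hence the error in Theorem~\ref{thm:typical} is $O_\varepsilon(\log n)$. Finally, $\Lambda(Z_{1\bullet})=\log N+O(\log n)$.
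\end{proof}

\section{Proof of Theorem~\ref{thm:ratio}}

Here the constants depend on $K$, and we may assume that $n$ is large. Put
\[
\Gamma:=2n\sum_if(x_i)-n^2f(\lambda),\qquad \Lambda_i:=\tfrac12\log\bigl(2\pi n\sigma^2(x_i)\bigr).
\]
Stirling's formula gives $\log\rG=\Gamma-2\sum\Lambda_i+O(\log n)$. The critical value $x_c$ is characterized by $2f'(x_c)=f'(\lambda)$.

We use one identity twice. Let $y_1,\ldots,y_n$ have average $\mu$. For a function $F(x,y)$, let $\widetilde F$ be obtained by subtracting the first order Taylor polynomial at $\mu$, first in $x$ and then in~$y$. Since $\sum(y_i-\mu)=0$,
\begin{equation}\label{eq:anova}
\sum_{i,j}F(y_i,y_j)=n\sum_i\bigl(F(y_i,\mu)+F(\mu,y_i)\bigr)-n^2F(\mu,\mu)+\sum_{i,j}\widetilde F(y_i,y_j).
\end{equation}

\subsection*{Upper bound}
By convexity, $V(Z_{i\bullet})\ge n\sigma^2(x_i)$. So Corollary~\ref{cor:sym} gives $\log(\rT/\rG)\le g(Z)-\Gamma+O(\log n)$.

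Let $\omega(s)=-\log(1-e^{-s})$. Then $f(x)=\min_{s>0}(\omega(s)+sx)$, with the minimum at $s=f'(x)$. Put $\alpha_0=f'(x_c)$ and $\alpha(x)=\max\{f'(x)-\alpha_0,\,1/n\}$, so that $\alpha(\lambda)=\alpha_0$. Let $F(x,y)=\omega(\alpha(x)+\alpha(y))$ and $s_i=\alpha(x_i)+\alpha_0$. By \eqref{eq:anova},
\begin{align*}
g(Z)&\le\sum_{i,j}F(x_i,x_j)+2n\sum_i\alpha(x_i)\,x_i\\
&=2n\sum_i\bigl(\omega(s_i)+s_ix_i\bigr)-n^2f(\lambda)+\sum_{i,j}\widetilde F(x_i,x_j).
\end{align*}
Since $|s_i-f'(x_i)|\le1/n+C(x_i-x_c)_+$, the first two terms add up to at most $\Gamma+CnQ+C$.

On an interval $I$ of constant radius around $\lambda$, the function $\alpha$ is smooth and at least~$c$. If $x\in I$, the derivatives of $F$ in $x$ are bounded uniformly in~$y$, and if also $y\in I$, so are the mixed derivatives. Moreover, $F\le C\log n$ everywhere. Hence $|\widetilde F(x,y)|\le C(x-\lambda)^2(y-\lambda)^2\log n$ in all cases, and the last sum is at most $CR^2\log n$.

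\subsection*{Lower bound}
Take either $t_i=0$ for all $i$, or $t_i=(x_i-x_c)_+$ for all $i$. Let $y_i=x_i-t_i$, with average $\mu$, and consider the matrix $M\in\cP$ with entries
\[
M_{ij}=y_iy_j/\mu+nt_i\mathbf 1_{i=j}.
\]
For $F(x,y)=f(xy/\mu)$ we have $\partial_x^2\partial_y^2F=2\mu^{-2}(1+xy/\mu)^{-3}\ge c$. So \eqref{eq:anova} gives
\[
g(M)\ \ge\ 2n\sum f(y_i)-n^2f(\mu)+c\Bigl(\sum(y_i-\mu)^2\Bigr)^2.
\]
For the first choice of $t$, this says that $g(M)\ge\Gamma+cR^2$. For the second, we use $f(\lambda)-f(\mu)\ge f'(\lambda)(\lambda-\mu)$ and obtain
\[
g(M)-\Gamma\ \ge\ 2n\sum_{t_i>0}\bigl(f(x_c)+f'(x_c)\,t_i-f(x_i)\bigr)\ \ge\ cnQ.
\]

It remains to bound the terms $\chi(M_\ell)$. Note that $\sum(y_i-\mu)^2\le R$. If $t_i=0$, then Lemma~\ref{lem:gauss} gives $\chi(M_{i\bullet})\le\Lambda_i+C(1+R)/n$. There are at most $CR$ indices with $t_i>0$. For them $V(M_{i\bullet})\le Cn(1+nt_i^2)$, so $\chi(M_{i\bullet})\le\Lambda_i+C+\sqrt n\,t_i$. The same bounds hold for the columns, and $\sqrt n\sum t_i\le C\sqrt{nQR}$.

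By Theorem~\ref{thm:main}, $\log(\rT/\rG)$ is therefore at least $cR^2-C(R+\log n)$, and also at least $cnQ-C(R+\log n)$. Averaging the two bounds and absorbing $CR$ completes the proof. \qed

\section{Proofs of Lemmas~\ref{lem:line} and~\ref{lem:gauss}}\label{sec:line}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:line}}]
First let $z$ be any positive vector with integer sum $a$, and let $s=\sqrt{V(z)}\ge1$. The variable $|Y^z|-a$ has mean $0$, variance $s^2$, fourth moment at most $Cs^4$, and a log-concave law $p$. So it falls into each of the intervals $\pm[cs,Cs]$ with probability at least~$c$. Thus there are integers $l_\pm\in[cs,Cs]$ with $p(\pm l_\pm)\ge c/s$, and by log-concavity $p\ge c/s$ on $[-l_-,l_+]$.

Suppose that $\max p=A/s$. One of the points $\pm l_\pm$ is at distance at least $cs$ from the mode, and $p\ge\sqrt{cA}/s$ on the half of this segment nearer to the mode. Hence $A\le C$. This proves (i) for~$P$. Furthermore, the ratio $\rho_l=p(-l)/p(0)$ is log-concave, is at most $C$, and is at least $c$ on $[-l_+,l_-]$. As $\rho_0=1$, it follows that $|\rho_l-1|\le Cl/s$ for all $l\ge0$.

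Now let $y$ attain the infimum defining $W(v)$. Scale it so that $y_j<1$ and the numbers $z_j=y_j/(1-y_j)$ add up to~$a$. Optimality of $y$ means that $v=\E[Y^z\mid|Y^z|=a]$. By the lack of memory of the geometric law,
\[
v_j=\sum_{l\ge1}y_j^l\,\rho_l,\qquad\text{while}\qquad z_j=\sum_{l\ge1}y_j^l .
\]
Therefore $v_j\le Cz_j$ and $|v_j-z_j|\le C\sigma^2(z_j)/s$. Also $v_j\ge cz_j(1-y_j^{l_-})\ge c'z_j$, because $1-y_j\ge1/(2s)$. In particular, $V(z)$ and $V(v)$ are comparable.

The optimal $\theta$ in \eqref{eq:chi} is $\theta_j=\int_{v_j}^{z_j}du/\sigma^2(u)=O(1/s)$. Adding a constant to all $\theta_j$ changes nothing, which gives~(ii). Finally, $h_a(y)=P(z)\prod(1+z_j)$, whence $\log W(v)=\log P(z)+g(v)+D(v\|z)$. This is (iii). Together with \eqref{eq:chi} it gives $P(z)\le e^{-\chi(v)}\le P(v)$, which completes~(i).
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:gauss}}]
Write $V=V(z)$, $\kappa=\kappa(z)$ and $D=D(v\|z)$. We first show that
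\begin{equation}\label{eq:llt}
-\log P(z)=\Lambda(z)+O(\kappa).
\end{equation}
By Lemma~\ref{lem:line}(i), we may assume that $\kappa$ is small. Let $\Psi(x)$ be the characteristic function of $(|Y^z|-a)/\sqrt V$. The fourth derivative of $\log\psi_{z_j}(e^{it})$ is at most $\sigma^2(z_j)+6\sigma^4(z_j)$ in absolute value, for all~$t$. So
\[
\log\Psi(x)=-x^2/2-i\beta x^3+O(\kappa x^4),
\]
where $\beta$ is real and $\beta^2\le\kappa$ by Cauchy--Schwarz. For $|x|\le c/\sqrt\kappa$, this gives
\[
\operatorname{Re}\Psi(x)=e^{-x^2/2}+O\bigl(\kappa(x^4+x^6)e^{-x^2/4}\bigr).
\]
The numbers $p_j=\sigma^2(z_j)/V$ add up to $1$ and are at most $\sqrt\kappa\le\frac14$. Hence for all $|x|\le\pi\sqrt V$ we have $|\Psi(x)|^{-2}\ge\prod(1+p_jx^2/3)\ge(1+x^2/12)^4$. Fourier inversion now gives \eqref{eq:llt}.

Next we show that
\begin{equation}\label{eq:comp}
\Lambda(z)+\log P(v)\le\tfrac12D+C\kappa .
\end{equation}
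We have
\[
D=\sum_j\int_{z_j}^{v_j}\frac{v_j-u}{\sigma^2(u)}\,du\ \ge\ \sum_j\frac{(v_j-z_j)^2}{2\sigma^2(\max\{v_j,z_j\})}\,.
\]
Thus $\sum(z_j-v_j)_+=\sum(v_j-z_j)_+\le\sqrt{2D\,V(v)}$. Since $V=a+\sum z_j^2$, the triangle inequality gives $\sqrt V\le(1+\sqrt{2D})\sqrt{V(v)}$. By Lemma~\ref{lem:line}(i), the left side of \eqref{eq:comp} is at most $\sqrt{2D}+C$. This suffices unless $D$ is bounded and $\kappa$ is small.

In the remaining case, $V\le CV(v)$. The integral formula for $D$ also gives $v_j\le C(1+z_j)$, so that $\sigma^4(v_j)\le C(v_j+z_j^4)$. Hence $\kappa(v)\le C\kappa$. Moreover,
\[
V-V(v)\le2\sum_jz_j(z_j-v_j)_+\le V\sqrt{8\kappa D},
\]
so $\Lambda(z)-\Lambda(v)\le\sqrt{8\kappa D}\le\frac12D+4\kappa$. Now \eqref{eq:llt} for $v$ gives \eqref{eq:comp}.

The second inequality of the lemma follows from \eqref{eq:comp} and $\chi(v)\ge-\log P(v)$. To prove the first one, for the vector $v$, take $z$ from Lemma~\ref{lem:line}(iii). Then $\kappa(z)\le C\kappa(v)$, and \eqref{eq:llt} and \eqref{eq:comp} give
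\[
\chi(v)\le\Lambda(z)-D+C\kappa(z)\le-\log P(v)+C\kappa(z)\le\Lambda(v)+C\kappa(v).\qedhere
\]
\end{proof}

\section{Final remarks}

\subsection{}
The function $\log\rL(M)$ is a variant of the Bethe entropy, in which a row and a column have to agree only on the mean of their common entry. For the permanent, concavity of the Bethe entropy is due to Vontobel \cite{Von}, and the lower bound is due to Gurvits \cite{Gur}. Our cell-by-cell gluing is modeled on the capacity inequalities for stable polynomials in \cite{AO,SV}, with Lemma~\ref{lem:ray} in place of stability. The covariance inequality inside Lemma~\ref{lem:prod} is of a type going back to Lupa\c s \cite{Lup}.

Anari and Rezaei \cite{AR} bound the permanent from above by exposing rows one at a time. Their loss is exponential, as it has to be for general matrices. The polynomial loss in Theorem~\ref{thm:main} comes from the monotonicity of the mean table, which is special to tables without forbidden cells.

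\subsection{}\label{ss:sharp}
Let $\ba=\bb=(1,\ldots,1)$, so that $\rT=n!$. By concavity and symmetry, $\rL(M)$ is maximal at the constant matrix. Thus $\rL=n^{2n-1}e^{-n(n-1)f(1/n)}$, and $\rT/\rL\sim\sqrt{2\pi n/e}$. So the exponent in Theorem~\ref{thm:main} is at least $\frac12$. We made no attempt to optimize it.

\subsection{}
Theorem~\ref{thm:main} does not give relative error $o(1)$, and the formulas in \cite{BH,CM,GM} are more precise in the regimes where they apply. A natural next step is to identify the remaining polynomial factor. We expect that a determinant like the one in \cite{BH} accounts for much of it.

\subsection{}
For a fixed number of rows, a deterministic fully polynomial approximation scheme is known \cite{GK+}. When both dimensions grow, the earlier deterministic polynomial time algorithms that we know of for arbitrary margins are based on the bounds in \cite{B1,BLP,LY}, and have approximation ratio at least exponential in $m+n$. It would be interesting to reduce the ratio in Corollary~\ref{cor:alg} to $1+\varepsilon$.

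\end{document}
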